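\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}

\title{Quadratic twists of rank exactly $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

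\begin{abstract}
Let $E/\Q$ be any elliptic curve whose $2$-torsion points are all rational. We prove that infinitely many quadratic twists of $E$ have Mordell--Weil rank exactly $2$. In fact, there are $\gg X^{1/4}(\log X)^{-8}$ such twists by squarefree integers of absolute value at most $X$. If $E$ has no rational cyclic $4$-isogeny, then the twists can be found in every local class of root number $+1$, and with no $2$-torsion in their Tate--Shafarevich groups.
\end{abstract}

\section{Introduction}
\subsection{Background and main results}
Let $E/\Q$ be an elliptic curve and write $E^d$ for its quadratic twist by $d$. A basic problem is to determine
\[
\mathcal{R}(E):=\{r:\ \rk E^d(\Q)=r\text{ for infinitely many squarefree }d\}.
\]
Non-vanishing theorems for $L$-functions \cite{BFH,MM}, together with the work of Gross--Zagier and Kolyvagin, show that $0,1\in\mathcal{R}(E)$ for every $E$. The value $2$ is of a different nature. Mestre \cite{Mes} constructed infinitely many twists of rank at least $2$. However, such twists have density zero \cite{Smi}, so statistical upper bounds for ranks say nothing about them. A first curve with $2\in\mathcal{R}(E)$ was exhibited only very recently, by Achenjang and Woo \cite{AW}. We settle the question for all curves with full rational $2$-torsion.

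\begin{theorem}\label{tMain}
Let $E/\Q$ be isogenous over $\Q$ to an elliptic curve with full rational $2$-torsion. Then $2\in\mathcal{R}(E)$. More precisely, for large $X$ we have
\[
\#\{d\text{ squarefree}:\ |d|\le X,\ \rk E^d(\Q)=2\}\gg_E X^{1/4}(\log X)^{-8}.
\]
\end{theorem}

No genericity assumption is made on $E$. Under a hypothesis that is standard in the study of $2$-Selmer groups, we can also prescribe the twists locally.

\begin{theorem}\label{tLocal}
Let $E/\Q$ have full rational $2$-torsion and no rational cyclic $4$-isogeny. Let $S$ be a finite set of places, and suppose that $E^{d_0}$ has root number $+1$. Then for large $X$ there are $\gg X^{1/4}(\log X)^{-8}$ squarefree $d$ with $|d|\le X$ such that $d/d_0\in\Q_v^{\times2}$ for all $v\in S$, and
\[
\rk E^d(\Q)=2,\qquad \Sha(E^d)[2]=0.
\]
\end{theorem}

Applying this to $y^2=x^3-x$ with $S=\{2,\infty\}$ and $d_0=1,2,3$ gives the following.

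\begin{corollary}
Each of the classes $1,2,3\bmod 8$ contains infinitely many positive squarefree $n$ for which $y^2=x^3-n^2x$ has rank exactly $2$.
\end{corollary}

The parity conjecture predicts odd rank for the other squarefree $n>0$. Our method does not reach curves outside the isogeny classes of Theorem \ref{tMain}, and the implied constants are ineffective.

\subsection{Related work}
Twist families of rank at least $2$ were studied by Stewart--Top \cite{ST} and Rubin--Silverberg \cite{RS}, among others. In the other direction, Kane \cite{Kan} showed that a positive proportion of the twists in Theorem \ref{tLocal} have a $2$-Selmer group of dimension $4$, but this produces no rational points.

The idea of obtaining exact ranks by making the factors of a discriminant prime, using additive combinatorics, and then performing a descent is due to Koymans--Pagano \cite{KP1} and Zywina \cite{Zy1}. Zywina \cite{Zy1,Zy2} found infinitely many curves of each rank $r\le4$ over every number field, in families with varying $j$-invariant. Savoie \cite{Sav} found curves of ranks $4$ and $6$ over $\Q(i)$ with $j=1728$. Koymans--Pagano \cite{KP2} showed that a generic curve with full rational $2$-torsion over a number field has a twist of rank $1$.

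The closest work to ours is \cite{AW}, which studies prime values of linear forms together with a quadratic form, and obtains infinitely many twists of rank exactly $2$ for one explicit curve. We need an analytic input of the same kind. A weak version is enough for us, and we prove it directly. Our main contribution is a descent that works for every curve.

\subsection{Outline of the paper and method of proof}
Section \ref{sPrelim} collects background material and introduces the family of twists that we use. It comes from three rational points of $E^d$ on a horizontal line. For $y^2=x^3-x$, this is the classical construction of three right triangles of equal area \cite[Chapter IV]{Dic}. The twisting parameter is a product of six linear forms and one quadratic form. In \S\ref{ssKernel} we bound the group of Selmer classes that can persist throughout the family.

Section \ref{sMain} contains the main argument. In \S\ref{ssReduce} we reduce both theorems to a statement about Selmer groups. For curves with a cyclic $4$-isogeny, we build the family on one curve and perform the descent on a $2$-isogenous one. In \S\ref{ssPrimes} we make the six linear forms prime and the quadratic form a product of two primes, up to fixed factors. As in Green--Sawhney \cite{GS}, a bilinear sum is controlled by Gowers norms. Taking one of the two primes very small, in the spirit of K\'atai \cite{Kat}, keeps this step short.

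We do not control the Legendre symbols among these eight primes. In \S\ref{ssData} we remove their influence with two auxiliary primes, so that the Selmer group depends only on local data. In \S\ref{ssMinimal} we shrink it by adjoining primes to the local data one at a time. The use of local data and of added primes follows Swinnerton-Dyer's method \cite{CSS,SSD}, and the reciprocity argument is close to that of Mazur--Rubin \cite{MR}.

\section{Preliminaries}\label{sPrelim}
Hilbert symbols, Legendre symbols and the Weil pairing $\langle\ ,\ \rangle$ are written additively, with values in $\F_2$, and are extended linearly to tensor products. The indices $j,k,m,n$ of roots and forms lie in $\Z/3\Z$.

\subsection{Descent on quadratic twists}\label{ssDescent}
Let $E:y^2=f(x)=(x-e_0)(x-e_1)(x-e_2)$ and $E^d:dy^2=f(x)$. Put
\[
V=E[2]=E^d[2],\qquad T_k=(e_k,0),\qquad \beta_m=e_{m+1}-e_{m-1}.
\]
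For a field $K\supseteq\Q$ we have $H^1(K,V)=V\otimes K^\times$. The Kummer map of $E^d$ sends a point $(x,y)$ with $y\neq0$ to the class $\xi$ with $\langle\xi,T_k\rangle=d(x-e_k)$. It sends $u\in V$ to $\delta_d(u):=\delta(u)+u\otimes d$, where
\begin{equation}\label{eDelta}
\delta(u)=\rho u\otimes(-1)+\sum_m\pi_mu\otimes\beta_m,\qquad \rho T_k=T_{k+1},\quad \pi_mu=\langle u,T_m\rangle T_m.
\end{equation}

Call a line $T\subset V$ \emph{stable} if $\delta(T)\subseteq T\otimes\Q^\times$. Since $\langle\delta(T_k),T_k\rangle=-\beta_{k-1}\beta_{k+1}$, the line spanned by $T_k$ is stable exactly when this number is a square. In that case we can write
\begin{equation}\label{eStable}
E:y^2=x(x+\kappa a^2)(x+\kappa b^2),\qquad E/T:y^2=x(x-\kappa(a+b)^2)(x-\kappa(a-b)^2),
\end{equation}
with $T$ spanned by $(0,0)$. In particular, $E$ then has a rational cyclic $4$-isogeny. The map $\delta$ acts on $T$ by $u\mapsto u\otimes\kappa$ and on $V/T$ by $u\mapsto u\otimes(-\kappa)$. We call $\kappa$ and $-\kappa$ the \emph{multipliers} of $T$ and $V/T$.

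We shall descend with coefficients $M=V$, and with $M=T$ or $V/T$ for a stable line $T$. Their duals under the Weil pairing are $M^*=V$, $V/T$ and $T$ respectively. Let $\cL_v(V,d)\subseteq V\otimes\Q_v^\times$ be the Kummer image. Let $\cL_v(T,d)$ be its intersection with $T\otimes\Q_v^\times$, and let $\cL_v(V/T,d)$ be its image in $(V/T)\otimes\Q_v^\times$. The groups $\cL_v(M,d)$ and $\cL_v(M^*,d)$ are annihilators of each other under the local Tate pairing. They define Selmer groups $\Sel_M(E^d)\subseteq M\otimes\Q^\times$.

Let $S_0$ be a finite set of places containing $\infty$ and $2$, outside which the $\beta_m$ are units. For $p\notin S_0$, the group $\cL_p(M,d)$ consists of the unramified classes if $\mathrm{val}_p(d)$ is even, and equals $\delta_d(M)$ if $\mathrm{val}_p(d)$ is odd. We use two further facts.

First, by Monsky \cite{Mon}, $\dim\Sel_V(E^d)$ is even if and only if the root number $w(E^d)$ is $+1$. For $p\notin S_0$, the local root number is $(-1)^{(-1,d)_p}$, so
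\begin{equation}\label{eRoot}
w(E^d)=\prod_{v\in S_0}w_v(E^d)(-1)^{(-1,d)_v}.
\end{equation}
This depends only on the square classes $(d_v)_{v\in S_0}$ of $d$, and it changes sign when $d_\infty$ does.

Second, for a stable line $T$, Cassels \cite{Cas} gives
\begin{equation}\label{eCassels}
\dim\Sel_{V/T}(E^d)-\dim\Sel_T(E^d)=\theta_T:=\sum_{v\in S_0}\bigl(\dim\cL_v(V/T,d_v)-1\bigr).
\end{equation}
Moreover, $\theta_T\equiv\dim\Sel_V(E^d)\bmod2$. Indeed, the image of $\Sel_V$ in $\Sel_{V/T}$ is the kernel of the alternating Cassels--Tate pairing.

\subsection{A family with two points}\label{ssFamily}
Let $E_1$ be a curve with full rational $2$-torsion. In this subsection and the next, $e_k$ and $\beta_m$ refer to $E_1$. Choose a model with $e_k\in3\Z$ and $e_0+e_1+e_2=0$. Let $\omega$ be a primitive cube root of unity and put $\sqrt{-3}=\omega-\omega^{-1}$. Then $e_k=\mathrm{Tr}(\omega^k\varepsilon)$, where $\varepsilon=\frac13\sum_k\omega^{-k}e_k\in\Z[\omega]$. We set
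\[
\nu=\varepsilon\bar\varepsilon=\tfrac19(\beta_{k-1}^2+\beta_{k-1}\beta_{k+1}+\beta_{k+1}^2).
\]
Define integral forms on the lattice $\Z[\omega]$ by
\[
A_m(\gamma)=\frac{\omega^m\gamma-\omega^{-m}\bar\gamma}{\sqrt{-3}},\qquad B_m(\gamma)=A_m(\varepsilon\gamma),\qquad Q(\gamma)=\gamma\bar\gamma,\qquad F=-3Q\prod_mA_mB_m.
\]
The letter $L$ always denotes one of the six linear forms, and $\tau$ denotes one of the seven forms. For $x_j=\mathrm{Tr}(\omega^j\varepsilon\gamma^2)/Q(\gamma)$, expanding gives
\begin{equation}\label{ePoints}
x_j-e_k=-3A_{k-j}B_{-j-k}/Q.
\end{equation}
Hence $(x_j,3/Q^2)$ is a point of $E_1^{F(\gamma)}$ for each $j$.

Put $K_L=\Q$ and $K_Q=\Q(\omega)$. We fix a zero $P_\tau$ of $\tau$ over $K_\tau$, and record the values of the other forms there:
\begin{equation}\label{eValues}
\begin{array}{lll}
P_{A_n}: & \gamma=\omega^{-n}, & A_{n\pm1}=\pm1,\quad B_m=-\beta_{m-n}/3,\quad Q=1;\\[2pt]
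P_{B_n}: & \gamma=\omega^{-n}\bar\varepsilon, & B_{n\pm1}=\pm\nu,\quad A_m=\beta_{n-m}/3,\quad Q=\nu;\\[2pt]
P_Q: & (\gamma,\bar\gamma)=(0,1), & A_m=-\omega^{-m}/\sqrt{-3},\quad B_m=\bar\varepsilon A_m.
\end{array}
\end{equation}
From now on $S_0$ also contains $3,5,7$ and all primes dividing $\nu\beta_0\beta_1\beta_2$. Thus $F$ has eight distinct roots modulo every $p\notin S_0$.

\subsection{Classes with trivial specialisations}\label{ssKernel}
Let $\cG$ be the group, taken modulo squares, of formal products of a nonzero rational constant, a power of $Q$, and an even number of the forms $L$. For a set of places $S$, let $\cG_S$ be the subgroup in which the constant is an $S$-unit.

Let $M$ be a finite $\F_2$-vector space with a linear map $\delta:M\to M\otimes\Q^\times$. An element of $M\otimes\cG$ has the form
\[
\xi=c+\sum_\tau\xi_\tau\otimes\tau,\qquad c\in M\otimes\Q^\times,\quad \xi_\tau\in M,\quad \sum_L\xi_L=0.
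\]
Put $\delta_F(u)=\delta(u)+u\otimes F$. The class $\xi+\delta_F(\xi_\tau)$ does not involve $\tau$, so we may define
\[
s_\tau(\xi)=\bigl(\xi+\delta_F(\xi_\tau)\bigr)(P_\tau)\in M\otimes K_\tau^\times,\qquad \cK_M=\bigcap_\tau\ker s_\tau.
\]

\begin{lemma}\label{lKernel}
\begin{itemize}
\item[(i)] If $E_1$ has no stable line and $M=E_1[2]$, then $\dim\cK_M\le4$.
\item[(ii)] Suppose that $E_1$ has exactly one stable line, with multiplier $\lambda$, and let $\dim M=1$. If $M$ has multiplier $\lambda$, then $\dim\cK_M=1$. If $M$ has multiplier $-\lambda$, then $\dim\cK_M\le3$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\delta_F(M)\subseteq\cK_M$. So $\dim\cK_M$ is $\dim M$ plus the dimension of the space of $\xi\in\cK_M$ with $\xi_Q=0$. Write such an element as $\xi=c+\sum_mu_m\otimes A_m+\sum_mv_m\otimes B_m$, and put $U=\sum u_m=\sum v_m$. By \eqref{eValues}, the equation $s_{A_n}(\xi)=0$ reads
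\begin{equation}\label{eAn}
c+\delta(u_n)+U\otimes(-3)+(u_{n-1}+u_n)\otimes(-1)+\sum_m(v_{m+n}+u_n)\otimes\beta_m=0.
\end{equation}
Summing over $n$ gives $c=\delta(U)+U\otimes(-3)$. Similarly, $s_{B_n}(\xi)$ equals
\[
c+\delta(v_n)+v_n\otimes(-3\nu)+(v_{n+1}+v_n)\otimes\nu+(v_{n-1}+v_n)\otimes(-\nu)+\sum_m(u_{n-m}+v_n)\otimes3\beta_m,
\]
and summing over $n$ gives $c=\delta(U)+U\otimes(-3\nu)$. Thus $U\otimes\nu=0$. Finally, $s_Q(\xi)=0$ says that $c=U\otimes\bar\varepsilon$ in $M\otimes\Q(\omega)^\times$.

We claim that $U=0$. If not, then $\nu$ is a square. Moreover, some $-\beta_{k-1}\beta_{k+1}$ is a square in $\Q(\omega)$. In case (ii) this holds by hypothesis, and in case (i) it holds because $\delta(U)=U\otimes\bar\varepsilon$ over $\Q(\omega)$. So $X=t\beta_{k+1}/\beta_{k-1}$ is a nonzero rational square for $t=-1$ or $t=3$. As $\nu$ is a square, $X$ is the abscissa of a rational point on
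\[
Y^2=X(X^2+tX+t^2).
\]
These two curves have conductors $24$ and $72$, and Mordell--Weil group $\Z/4\Z$ \cite{Cre}. Their affine rational points have $X\in\{0,|t|\}$. Hence $t=-1$ and $X=1$, which gives $\beta_k=0$. This contradiction proves the claim, and it follows that $c=0$.

(i) Put $z_n=u_{n-1}+u_n+\rho u_n$ and $w_{m,n}=v_{m+n}+u_n+\pi_mu_n$. Since $\sum_m\pi_m=1$, we have $\sum_mw_{m,n}=0$. By \eqref{eDelta}, equation \eqref{eAn} becomes
\[
z_n\otimes(-1)+w_{0,n}\otimes\beta_0\beta_2+w_{1,n}\otimes\beta_1\beta_2=0.
\]
The $\beta_m$ sum to zero, so after a cyclic relabelling $\beta_0\beta_1>0>\beta_0\beta_2$. Neither $-\beta_0\beta_2$ nor $-\beta_1\beta_2$ is a square. So the only possible relation modulo squares among $-1$, $\beta_0\beta_2$ and $\beta_1\beta_2$ is that the last two agree. Whether or not it holds, we obtain $z_n=0$ and $w_{2,n}=w_{0,n}+w_{1,n}=0$ for all $n$. These equations determine $\xi$ from $u_0$, so $\dim\cK_M\le2+2$.

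(ii) Relabel so that $T_2$ spans the stable line. Modulo squares, we then have $\beta_1=-\beta_0=\lambda$ and $\beta_0\beta_2\ne\pm1$. Write the multiplier of $M$ as $\sigma\beta_0$ with $\sigma=\pm1$. Then \eqref{eAn} becomes
\[
u_n\otimes\sigma+(u_{n-1}+v_{n+1})\otimes(-1)+(v_{n+2}+u_n)\otimes\beta_0\beta_2=0.
\]
Hence $v_{n+2}=u_n$ for all $n$, and therefore $u_n\otimes\sigma=0$. If $\sigma=-1$, then $\xi=0$. If $\sigma=1$, then $\xi$ is determined by $u_0$ and $u_1$.
\end{proof}

\subsection{Analytic tools}
Let $\Lambda$ be the von Mangoldt function. Given $X$, put $Y=\exp((\log X)^{1/10})$. Let $\Lambda^\sharp(n)$ equal $\prod_{p\le Y}(1-1/p)^{-1}$ if $n$ has no prime factor $p\le Y$, and $0$ otherwise. Leng \cite[\S5]{Len}, using the inverse theorem of Leng--Sah--Sawhney \cite{LSS}, proved the Gowers norm estimate
\begin{equation}\label{eLeng}
\|\Lambda-\Lambda^\sharp\|_{U^k[X]}\ll_{k,B}(\log X)^{-B}\qquad(k\ge2,\ B>0);
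\end{equation}
see also \cite[\S4]{GS}. We combine this with the generalised von Neumann inequality \cite[\S2]{GW}. If $\psi_1,\dots,\psi_t$ are affine forms on $\F_q^2$ with pairwise independent linear parts, where $q$ is prime and $t\ge3$, then
\begin{equation}\label{eNeumann}
\Bigl|q^{-2}\sum_{w\in\F_q^2}\prod_if_i(\psi_i(w))\Bigr|\le\|f_1\|_{U^{t-1}(\F_q)}\prod_{i\ge2}\|f_i\|_\infty.
\end{equation}

We also need the prime number theorem in $\Z[\omega]$. Put $\varpi(z)=\log Q(z)$ if $z$ is a prime element, and $\varpi(z)=0$ otherwise. Fix a bounded open convex set $\Omega\subset\mathbb{C}$ whose closure avoids $0$. For large $Z$, an ideal $\mathfrak{q}$ of norm at most $\exp((\log Z)^{1/4})$, and $z_0$ coprime to $\mathfrak{q}$, we have
\begin{equation}\label{eMitsui}
\sum_{z\in Z\Omega,\ z\equiv z_0\bmod\mathfrak{q}}\varpi(z)=\frac{c_\Omega Z^2}{\varphi(\mathfrak{q})}(1+\eta)+O\bigl(Z^2\exp(-(\log Z)^{1/3})\bigr).
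\end{equation}
Here $c_\Omega>0$ and $|\eta|\le1$. Moreover, $\eta=0$ unless $\mathfrak{q}$ is divisible by a certain ideal $\mathfrak{f}=\mathfrak{f}(Z)$, whose norm is $\gg_B(\log Z)^B$ for every $B$.

This follows from Kai's form of Mitsui's theorem \cite{Kai}, in which $\eta$ comes from a possible Siegel zero. By the zero-free region modulo a product of two conductors, at most one primitive character in our range has a zero larger than $1-c/(\log Z)^{1/4}$. We take $\mathfrak{f}$ to be its conductor, which is large by Siegel's bound \cite{Fog}. Any other Siegel zero is absorbed by the error term.

\section{Twisting and prime values}\label{sMain}
Throughout this section, $E$ and $E_1$ are curves over $\Q$ with full rational $2$-torsion. The form $F$ is attached to $E_1$, while $V$, $\delta$, the stable lines and the Selmer groups are attached to $E$. The set $S_0$ satisfies the requirements of Section \ref{sPrelim} for both curves. Our goal is the following result.

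\begin{theorem}\label{tTech}
Let $d_v\in\Q_v^\times$ be given for $v\in S_0$. Assume that
\begin{itemize}
\item[(a)] the root number \eqref{eRoot} attached to $(d_v)$ is $+1$;
\item[(b)] $\dim\cK_V\le4$;
\item[(c)] every stable line $T$ satisfies $\dim\cK_T+\dim\cK_{V/T}\le4$ and $\theta_T\ge2\dim\cK_{V/T}-4$.
\end{itemize}
Then for large $X$ there are $\gg X^{1/4}(\log X)^{-8}$ squarefree $d$ with $|d|\le X$ such that $d/d_v\in\Q_v^{\times2}$ for all $v\in S_0$, and
\[
\dim\Sel_V(E^d)\le4,\qquad \rk E_1^d(\Q)\ge2.
\]
\end{theorem}

\subsection{Deducing the main results}\label{ssReduce}
We have $\dim\Sel_V(E^d)=2+\rk E^d(\Q)+\dim\Sha(E^d)[2]$. So if $E$ and $E_1$ are isogenous, the twists in Theorem \ref{tTech} satisfy $\rk E^d(\Q)=2$ and $\Sha(E^d)[2]=0$.

\begin{proof}[Proof of Theorem \ref{tLocal}]
Take $E_1=E$, $S_0\supseteq S$ and $d_v=d_0$. Then (a) holds by assumption. There is no stable line, so (b) is Lemma \ref{lKernel}(i) and (c) is empty.
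\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
We may replace $E$ by any isogenous curve, so assume that it has full rational $2$-torsion. If it has no stable line, we argue as above, choosing $d_\infty$ so that (a) holds. Otherwise there are two cases.

\emph{Case 1: no curve in the isogeny class has two stable lines.} Let $T$ be the stable line of $E$, write $E$ as in \eqref{eStable}, and take $E_1=E/T$. Then $E_1$ has exactly one stable line, with multiplier $-\kappa$. Lemma \ref{lKernel}(ii) gives
\begin{equation}\label{eKT}
\dim\cK_T\le3,\qquad \dim\cK_{V/T}=1.
\end{equation}
This implies (b), because $0\to\cK_T\to\cK_V\to\cK_{V/T}$ is exact. For finite $v\in S_0$, choose $d_v$ so that $\kappa d_v$ has odd valuation. Then $\cL_v(V/T,d_v)$ contains the nontrivial class $-\kappa d_v$, so $v$ contributes at least $0$ to $\theta_T$. Choose $d_\infty$ so that (a) holds. Then $\theta_T\ge-1$, which gives (c).

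\emph{Case 2: some curve in the class has two stable lines $T,T'$.} Take this curve for $E$. It has the form
\[
y^2=x(x+\kappa a^2)(x+\kappa c^2),\qquad a^2+b^2=c^2,
\]
with $a,b,c$ coprime positive integers, and with $T$ and $T'$ spanned by $(0,0)$ and $(-\kappa c^2,0)$. The third line is not stable. Exchanging $T$ and $T'$ exchanges $a$ and $b$, so we may assume that $b$ is odd.

Take $E_1=E/T$. By \eqref{eStable}, a second stable line on $E_1$ would force $ac$ to be a square. This is excluded by Fermat's theorem on $x^4-y^4=z^2$. So \eqref{eKT} and (b) hold as before. The multipliers of $T'$ and $V/T'$ are $-\kappa$ and $\kappa$, so $\dim\cK_{T'}=1$ and $\dim\cK_{V/T'}\le3$. It remains to arrange (a), $\theta_T\ge-2$ and $\theta_{T'}\ge2$.

Fix a prime dividing $b$ and a prime dividing $c$. At each of these two odd primes $p$, take $d_p=-\kappa$. After moving $T'$ to the origin, the twist is $y^2=x(x+b^2)(x+c^2)$ over $\Q_p$. Every $x\in\Q_p$ of valuation $1$ is the abscissa of a point on this curve. Hence $\dim\cL_p(V/T',d_p)=2$.

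At the other finite $v\in S_0$, let $\kappa d_v$ have odd valuation. These places contribute at least $0$ to both $\theta_T$ and $\theta_{T'}$. Choose $d_\infty$ so that (a) holds. Every place contributes at least $-1$, so $\theta_{T'}\ge1$ and $\theta_T\ge-3$. Both numbers are even by (a), and the required bounds follow.
\end{proof}

\subsection{Finding prime values}\label{ssPrimes}
\begin{definition}
A \emph{datum} $D$ consists of a finite set of places $S\supseteq S_0$ and elements $\gamma_v\in\Q_v\otimes\Q(\omega)$ for $v\in S$, integral when $v$ is finite, with $F(\gamma_v)\ne0$. We say that $\gamma\in\Z[\omega]$ \emph{approximates} $D$ if for every $v\in S$ the ratios $L(\gamma)/L(\gamma_v)$ are squares in $\Q_v^\times$ and $\gamma/\gamma_v$ is a square in $\Q_v\otimes\Q(\omega)$.
\end{definition}

\begin{proposition}\label{pPrimes}
Let $D$ be a datum, let $h$ be a positive integer supported on $S$, and let $\alpha_0\in\Z[\omega]$ be coprime to $S$. There are $n_L\in\Z$ and $\gamma_0\in\Z[\omega]$, supported on $S$, with the following property. For large $N$, there are $\gg N^2(\log N)^{-8}$ elements $\gamma$ with $|\gamma|\ll N$ that approximate $D$ and satisfy
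\[
L(\gamma)=n_Lq_L,\qquad \gamma=\gamma_0\alpha z,\qquad \alpha\equiv\alpha_0\bmod h.
\]
Here $\alpha,z\in\Z[\omega]$, and the $q_L$, $Q(\alpha)$, $Q(z)$ are eight distinct primes outside $S$.
\end{proposition}

\begin{proof}
Let $\gamma_0$ have the same valuations as the $\gamma_p$ above the primes $p\in S$, and no other prime factors. Let $n_L$ have the sign of $L(\gamma_\infty)$ and the valuation of $L(\gamma_p)$ at each $p\in S$. Put $\tilde L(\gamma')=L(\gamma_0\gamma')/n_L$.

Replace $h$ by a multiple that is divisible by the $n_L$ and by high powers of all primes in $S$. We can then choose $z_0$ coprime to $h$ with the following property. If $\alpha\equiv\alpha_0$ and $z\equiv z_0\bmod h$, then $\gamma_0\alpha z$ approximates $D$ at the finite places, and the $\tilde L(\alpha z)$ are integers coprime to $h$. Choose small open parallelograms $\Omega_1,\Omega_2\subset\mathbb{C}$, with sides parallel to $1$ and $\omega$, such that all the $\tilde L$ are positive on the closure of $\Omega_1\Omega_2$.

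Put $H=(\log N)^8$ and $Z=N/H$, and define
\[
\mathcal{A}=\{\alpha\in H\Omega_1:\alpha\equiv\alpha_0\bmod h,\ Q(\alpha)\text{ prime}\},\qquad
\mathcal{Z}=\{z\in Z\Omega_2:z\equiv z_0\bmod h\}.
\]
By \eqref{eMitsui}, we have $|\mathcal{A}|\asymp H^2/\log H$. The values $\tilde L(\alpha z)$ lie in $[1,X]$ for some $X\asymp N$, and we define $\Lambda^\sharp$ and $Y$ using this $X$. For functions $f_L$ on $[1,X]$, put
\[
\Phi((f_L))=\sum_{\alpha\in\mathcal{A}}\sum_{z\in\mathcal{Z}}\varpi(z)\prod_Lf_L(\tilde L(\alpha z)).
\]

\emph{The error terms.} Suppose that every $f_L$ is real and $O(\log N)$, and that one of them is $\Lambda-\Lambda^\sharp$. We claim that $\Phi\ll N^2/\log N$. By Cauchy--Schwarz,
\begin{equation}\label{eCS}
|\Phi|^2\ll Z^2(\log N)^2\sum_{\alpha,\alpha'\in\mathcal{A}}\Bigl|\sum_{z\in\mathcal{Z}}\prod_Lf_L(\tilde L(\alpha z))f_L(\tilde L(\alpha'z))\Bigr|.
\end{equation}
Two of the twelve linear forms in $z$ can be proportional only if $\alpha'/\alpha\in\mathbb{R}\cdot P_{L'}/P_L$ for some $L,L'$. Since $\alpha'$ is a primitive lattice vector, this leaves $O(1)$ choices of $\alpha'$ for each $\alpha$. These pairs contribute $\ll Z^4H^2(\log N)^{14}=N^4(\log N)^{-2}$ to \eqref{eCS}.

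For any other pair, write $z=z_0+h(w_1+w_2\omega)$, so that $w=(w_1,w_2)$ runs over a box. The twelve forms become affine forms in $w$ with integer coefficients. Their linear parts have size $O(H)$, so they remain pairwise independent modulo a prime $q$ with $2^{12}X<q\ll N$. View the $f_L$ as functions on $\F_q$, extended by zero.

The Fourier coefficients of the indicator function of the box have $\ell^1$-norm $O((\log N)^2)$. Each character of $\F_q^2$ can be absorbed into two of the other eleven functions, since any two of the linear parts form a basis. By \eqref{eNeumann} and \eqref{eLeng}, the inner sum in \eqref{eCS} is therefore $\ll_BN^2(\log N)^{13-B}$. Taking $B=33$ proves the claim.

\emph{The main term.} Fix $\alpha\in\mathcal{A}$. For a prime $p\notin S$, let $g(p)$ be the proportion of units $z\in\Z[\omega]/p$ with $p\mid\prod_L\tilde L(\alpha z)$. If $p=Q(\alpha)$, then $g(p)=0$. Otherwise these $z$ lie on six distinct lines, and $g(p)$ is $6/(p-1)$ or $6/(p+1)$ according as $p$ is split or inert. Note that $g(p)\le3/5$, as $p\ge11$. Extend $g$ multiplicatively.

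Let $s$ be a constant, and let $k\le Y^s$ be squarefree and composed of primes $p\le Y$ outside $S$. Then \eqref{eMitsui} gives
\[
\sum_{z\in\mathcal{Z},\ k\mid\prod_L\tilde L(\alpha z)}\varpi(z)=g(k)\frac{c_{\Omega_2}Z^2}{\varphi(h\Z[\omega])}+R_k,\qquad
R_k\ll g(k)Z^2\mathbf{1}_{\mathfrak{f}\mid hk}+k^2Z^2e^{-(\log Z)^{1/3}}.
\]
The $k$ with $\mathfrak{f}\mid hk$, if there are any, are multiples of a single $k_1\gg_B(\log N)^B$. The sum of $g(k)$ over them is $\ll k_1^{-1/2}(\log Y)^6$. Hence $\sum_k|R_k|\ll Z^2/\log N$.

Take $s$ large and apply the fundamental lemma of the sieve in dimension $6$ \cite[Lemma 6.3]{IK}. It shows that the $z$ for which $\prod_L\tilde L(\alpha z)$ has no prime factor up to $Y$ have total weight $\gg Z^2(\log Y)^{-6}$, uniformly in $\alpha$. Therefore
\[
\Phi(\Lambda^\sharp,\dots,\Lambda^\sharp)\gg|\mathcal{A}|Z^2\gg N^2/\log\log N.
\]

\emph{Conclusion.} Replacing $\Lambda^\sharp$ by $\Lambda$ one form at a time, we get $\Phi(\Lambda,\dots,\Lambda)\gg N^2/\log\log N$. The terms in which $Q(z)$ is not prime, or some $\tilde L(\alpha z)$ is a proper prime power, contribute $O(N^{7/4})$. Every other term is $O((\log N)^7)$, and $\gamma=\gamma_0\alpha z$ determines $\alpha$ and $z$ up to units. This gives the stated count.

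The primes $q_L\asymp N$ differ from $Q(\alpha)\asymp H^2$ and $Q(z)\asymp Z^2$. They also differ from each other, because a prime outside $S$ dividing two of the $L(\gamma)$ would divide $\gamma$.
\end{proof}

\begin{lemma}\label{lRank}
If $\gamma$ is as in Proposition \ref{pPrimes} and $d=F(\gamma)$, then $\rk E_1^d(\Q)\ge2$.
\end{lemma}

\begin{proof}
In this proof, $T_k$ refers to $E_1$. By \eqref{ePoints}, the Kummer class $\xi_j$ of $(x_j,3/Q^2)$ satisfies
\[
\langle\xi_j,T_k\rangle=\prod_{m\ne k-j}A_m(\gamma)\prod_{m\ne-j-k}B_m(\gamma).
\]
So $\xi_j$ has valuation $0$ at $Q(\alpha)$ and valuation $T_j$ at $q_{A_0}$. The class of a $2$-torsion point $u$ has valuation $u$ at $Q(\alpha)$. Hence $\xi_0$, $\xi_1$ and the torsion classes span a space of dimension $4$.
\end{proof}

\subsection{Selmer groups of local data}\label{ssData}
Let $D$ be a datum, and let $M$ be $V$, or $T$ or $V/T$ for a stable line $T$. For $\xi\in M\otimes\cG_S$, the class $s_\tau(\xi)$ is represented by $S$-units. Using Hilbert symbols over $\Q$ and over $\Q(\omega)$, define elements of $M$ by
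\[
r_L(\xi)=\sum_{v\in S}\bigl(s_L(\xi),L(\gamma_v)\bigr)_v,\qquad r_Q(\xi)=\sum_{v\in S}\sum_{w\mid v}\bigl(s_Q(\xi),\gamma_v\bigr)_w.
\]

\begin{definition}
The group $\Sel_M(D)$ consists of the $\xi\in M\otimes\cG_S$ such that
\begin{itemize}
\item $\xi(\gamma_v)\in\cL_v(M,F(\gamma_v))$ for all $v\in S$;
\item $r_L(\xi)$ is the same for all six $L$;
\item $r_Q(\xi)=0$.
\end{itemize}
\end{definition}

Note that $\Sel_T(D)=\Sel_V(D)\cap(T\otimes\cG)$.

Let $\fp$ be a degree one prime of $K_\tau$ above $p\notin S$. Write $\ell_\fp(\xi)\in M$ for the Legendre symbol of $s_\tau(\xi)$ at $\fp$. Say that $\gamma\in\Z_p[\omega]$ has \emph{type} $(\tau,\fp)$ if $\tau(\gamma)$ has valuation $1$, the other six forms are units at $\gamma$, and, in the case $\tau=Q$, the prime $\fp$ divides $\gamma$. Such a $\gamma$ is congruent modulo $\fp$ to a unit multiple of $P_\tau$. As $\xi+\delta_F(\xi_\tau)$ is homogeneous of even degree, we obtain
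\begin{equation}\label{eLocal}
\xi(\gamma)=\delta_{F(\gamma)}(\xi_\tau)+s_\tau(\xi)\qquad\text{in }M\otimes\Q_p^\times.
\end{equation}
In particular, $\xi(\gamma)\in\cL_p(M,F(\gamma))$ if and only if $\ell_\fp(\xi)=0$. If $\gamma$ is as in Proposition \ref{pPrimes}, then Hilbert reciprocity gives
\begin{equation}\label{eRec}
r_L(\xi)=\ell_{q_L}(\xi),\qquad r_Q(\xi)=\ell_{\alpha}(\xi)+\ell_{z}(\xi).
\end{equation}

\begin{proposition}\label{pCompare}
Let $D$ be a datum. For large $X$ there are $\gg X^{1/4}(\log X)^{-8}$ squarefree $d$ with $|d|\le X$ such that $d/F(\gamma_v)\in\Q_v^{\times2}$ for all $v\in S$, $\rk E_1^d(\Q)\ge2$, and $\Sel_M(E^d)\cong\Sel_M(D)$ for every $M$.
\end{proposition}

\begin{proof}
Choose distinct primes $p_0,p_1\notin S$ that are squares modulo each other and split completely in the field obtained from $\Q(\omega)$ by adjoining the square roots of all its $S$-units. Each $p_i$ is then a square in $\Q_v$ for every $v\in S$.

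Identify $\Z_{p_i}[\omega]$ with $\Z_{p_i}^2$. Enlarge $D$ by setting $\gamma_{p_i}=(p_i\mu_i,\mu_i)$, where $\mu_0$ is a non-square unit and $\mu_1=1$. By \eqref{eValues}, modulo squares of $\Q_{p_i}$ we have
\[
L(\gamma_{p_i})=\mu_i,\qquad Q(\gamma_{p_i})=F(\gamma_{p_i})=p_i.
\]
Apply Proposition \ref{pPrimes} to the enlarged datum, choosing $\alpha_0$ so that $Q(\alpha)$ is a square modulo $p_0$ and a non-square modulo $p_1$. The $S$-units are squares modulo $p_i$, and $Q(\gamma_0)$ is $p_0p_1$ times an $S$-unit. Hence $Q(z)$ has the same two symbols as $Q(\alpha)$. By quadratic reciprocity:
\begin{equation}\label{eSymbols}
\begin{array}{l}
p_0\text{ is a non-square modulo each }q_L\text{, and a square modulo }Q(\alpha)\text{ and }Q(z);\\
p_1\text{ is a square modulo each }q_L\text{, and a non-square modulo }Q(\alpha)\text{ and }Q(z).
\end{array}
\end{equation}
For $\xi\in M\otimes\cG_S$, the classes $s_\tau(\xi)$ are trivial above $p_0$ and $p_1$. So enlarging $D$ does not change $r_\tau(\xi)$, and \eqref{eRec} holds.

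Put $d=F(\gamma)$. A class in $\Sel_M(E^d)$ is unramified outside $S$, $p_0$, $p_1$ and the eight new primes. Every class with this property can be written uniquely as
\[
\xi(\gamma)+u_0\otimes A_0(\gamma)+u_1\otimes Q(\alpha)+y_0\otimes p_0+y_1\otimes p_1,\qquad \xi\in M\otimes\cG_S,\quad u_i,y_i\in M.
\]
We determine when it satisfies the local conditions.
\begin{itemize}
\item At $p_i$, the local condition is $M\otimes p_i$, and it contains $\xi(\gamma)$ by \eqref{eLocal}. So the class satisfies it exactly when $u_i=0$. Assume this from now on.
\item At $v\in S$, the condition is $\xi(\gamma_v)\in\cL_v(M,d)$.
\item At $q_L$, it is $r_L(\xi)=y_0$, by \eqref{eLocal}, \eqref{eRec} and \eqref{eSymbols}.
\item At $Q(\alpha)$ and $Q(z)$, it is likewise $\ell_\alpha(\xi)=y_1=\ell_z(\xi)$.
\end{itemize}
By \eqref{eRec}, suitable $y_0$ and $y_1$ exist if and only if $\xi\in\Sel_M(D)$, and they are then unique. This gives the isomorphism.

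The rank bound is Lemma \ref{lRank}. Finally, $|F(\gamma)|\ll N^8$. The squarefree part of $F(\gamma)$ determines the $q_L$, and hence $\gamma$, up to $O(1)$ choices. Taking $N\asymp X^{1/8}$ gives the count.
\end{proof}

\subsection{Finding a minimal datum}\label{ssMinimal}
Let $\fp$ be a degree one prime of $K_\tau$ above $p\notin S$. We \emph{adjoin} $(\tau,\fp)$ to $D$ by adding $p$ to $S$ and choosing $\gamma_p$ of type $(\tau,\fp)$. Call the new datum $D'$, and write $r'$ for the associated maps.

Each $\xi'\in M\otimes\cG_{S\cup\{p\}}$ is uniquely of the form $\xi''+y(\xi')\otimes p$ with $\xi''\in M\otimes\cG_S$. For every form $\sigma$ among the seven,
\begin{equation}\label{ey}
s_\sigma(\xi')=s_\sigma(\xi'')+y(\xi')\otimes p.
\end{equation}
Thus $y(\xi')$ is the valuation of $s_\sigma(\xi')$ at any prime above $p$.

\begin{lemma}\label{lAdjoin}
Let $\xi\in\Sel_M(D)$. Then:
\begin{itemize}
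\item[(i)] every $\xi'\in\Sel_M(D')$ satisfies $s_\tau(\xi')=\delta_{F(\gamma_p)}(y(\xi'))$ in $M\otimes\Q_p^\times$;
\item[(ii)] the kernel of $y$ on $\Sel_M(D')$ equals the kernel of $\ell_\fp$ on $\Sel_M(D)$;
\item[(iii)] every $\xi'\in\Sel_{M^*}(D')$ satisfies $\langle\ell_\fp(\xi),y(\xi')\rangle=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The class $\xi'(\gamma_p)$ has valuation $\xi'_\tau+y(\xi')$. So the local condition at $p$ says that it equals $\delta_{F(\gamma_p)}(\xi'_\tau+y(\xi'))$. By \eqref{eLocal} and \eqref{ey}, this is equivalent to the equation in (i). When $y(\xi')=0$, the equation reads $\ell_\fp(\xi')=0$. On $M\otimes\cG_S$ we have
\begin{equation}\label{erprime}
r'_\tau=r_\tau+\ell_\fp,\qquad r'_\sigma=r_\sigma\quad(\sigma\ne\tau).
\end{equation}
This proves (ii).

For (iii), take $\gamma$ as in Proposition \ref{pPrimes} for $D'$, and put $d=F(\gamma)$. The local Tate pairings of $\xi(\gamma)$ and $\xi'(\gamma)$ sum to zero. They vanish at the places in $S$, and at the odd primes where both classes are unramified.

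At a prime outside $S_0$ where $d$ has valuation $1$, consider classes $\delta_d(u)+\eta$ and $\delta_d(u')+\eta'$. Suppose that $\eta$ and $\eta'$ are unramified, with Legendre symbols $l$ and $l'$. Then the two classes pair to $\langle u,l'\rangle+\langle l,u'\rangle$. By \eqref{eLocal}, the prime $p$ therefore contributes $\langle\ell_\fp(\xi),\xi'_\tau+y(\xi')\rangle$. By \eqref{eLocal} and \eqref{eRec}, the eight new primes together contribute
\[
\sum_\sigma\bigl(\langle\xi_\sigma,r'_\sigma(\xi')\rangle+\langle r'_\sigma(\xi),\xi'_\sigma\rangle\bigr).
\]
Now $r'_L(\xi')$ and $r_L(\xi)$ do not depend on $L$, while $\sum_L\xi_L=0$ and $\sum_L\xi'_L=0$. Also $r'_Q(\xi')=0$ and $r_Q(\xi)=0$. By \eqref{erprime}, the displayed sum reduces to $\langle\ell_\fp(\xi),\xi'_\tau\rangle$. Adding the contributions gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tTech}]
The form $F$ has a simple rational zero at $\gamma=1$, so it takes every square class of $\Q_v$ near that point. Hence there are data with $F(\gamma_v)/d_v\in\Q_v^{\times2}$ for all $v\in S_0$, and we consider only these. By Proposition \ref{pCompare}, it suffices to find one with $\dim\Sel_V(D)\le4$.

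The same proposition, with (a) and \eqref{eCassels}, shows that $\dim\Sel_V(D)$ is always even, and that every stable line $T$ satisfies
\begin{equation}\label{eTheta}
\dim\Sel_{V/T}(D)=\dim\Sel_T(D)+\theta_T.
\end{equation}
Call $D$ \emph{minimal} if $\dim\Sel_V(D)$ is as small as possible. Suppose, for a contradiction, that this minimum is at least $6$.

Let $D$ be minimal. A \emph{move} consists of adjoining a pair $(\tau,\fp)$ for which $\ell_\fp$ is nonzero on $\Sel_V(D)$. By Lemma \ref{lAdjoin}(ii) and (iii),
\[
\dim\Sel_V(D')\le\dim\Sel_V(D)+2-2\dim\ell_\fp(\Sel_V(D)).
\]
By minimality, the image $\ell_\fp(\Sel_V(D))$ is a line and $D'$ is again minimal. Moreover, $y(\Sel_V(D'))$ is this same line, since a line in $V$ is its own orthogonal complement.

\emph{Step 1: making the specialisations almost injective.} By \eqref{ey} and Lemma \ref{lAdjoin}(ii), a move replaces the kernel of each $s_\sigma$ on $\Sel_V(D)$ by its intersection with $\ker\ell_\fp$. Suppose that one of these kernels contains some $\xi\notin\cK_V$. Then $s_\tau(\xi)\neq0$ for some $\tau$, and the Chebotarev density theorem gives a move with $\ell_\fp(\xi)\ne0$.

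After finitely many moves, all seven kernels therefore lie in $\cK_V$. We call a minimal datum with this property \emph{reduced}. A move takes a reduced datum to a reduced datum.

\emph{Step 2: finding a common line.} Let $D$ be reduced. By (b), the space $W_\tau=s_\tau(\Sel_V(D))$ has dimension at least $2$. By Chebotarev, the Legendre symbols at degree one primes form a linear space of maps $W_\tau\to V$ whose common kernel is zero. We saw above that all these maps have rank at most $1$.

Suppose that two nonzero maps in this space have different images. Then they have the same kernel, since their sum has rank at most $1$. Any other nonzero map differs in image from one of the two, so it also has this kernel. This is impossible, as $\dim W_\tau\ge2$. Hence $W_\tau\subseteq T_\tau(D)\otimes K_\tau^\times$ for a unique line $T_\tau(D)\subset V$.

A move exists, because $\Sel_V(D)\not\subseteq\cK_V$. After any move, $\Sel_V(D)\cap\Sel_V(D')$ has dimension at least $5$, so it is not killed by any $s_\sigma$. Hence $T_\sigma(D')=T_\sigma(D)$ for every $\sigma$. By \eqref{ey}, each $T_\sigma(D')$ equals the line $y(\Sel_V(D'))$. So the seven lines coincide. Their common value $T$ is unchanged by moves.

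\emph{Step 3: the line is stable.} Let $u$ span $T$, and suppose that $\langle\delta(u),u\rangle$ is not a square. Any two nontrivial square classes are simultaneously non-residues at infinitely many degree one primes. So there is a move $(A_0,p)$ for which $\langle\delta(u),u\rangle$ is a non-square modulo $p$.

Take $\xi'\in\Sel_V(D')$ with $y(\xi')=u$. By Lemma \ref{lAdjoin}(i), we have $s_{A_0}(\xi')=\delta(u)+u\otimes F(\gamma_p)$ in $V\otimes\Q_p^\times$. The left side lies in $T\otimes\Q_p^\times$ and the right side does not. This contradiction shows that $T$ is stable. If $E$ has no stable line, the proof is now complete.

\emph{Step 4: descent by isogeny.} Put $k=\dim\cK_{V/T}$. By Step 2, the image of $\Sel_V(D)$ in $(V/T)\otimes\cG$ lies in $\cK_{V/T}$. Hence $\dim\Sel_T(D)\ge6-k$. By (c) and \eqref{eTheta},
\[
\dim\Sel_T(D)>4-k\ge\dim\cK_T,\qquad \dim\Sel_{V/T}(D)\ge(6-k)+(2k-4)>k.
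\]
So we can choose $\eta\in\Sel_T(D)\setminus\cK_T$ and $\xi\in\Sel_{V/T}(D)\setminus\cK_{V/T}$. Take $\tau$ with $s_\tau(\xi)\ne0$. Since $D$ is reduced, we also have $s_\tau(\eta)\ne0$.

By Chebotarev, there is a move $(\tau,\fp)$ with $\ell_\fp(\eta)\neq0$ and $\ell_\fp(\xi)\neq0$. Lemma \ref{lAdjoin}(iii), applied to $\xi$, shows that $y$ vanishes on $\Sel_T(D')$. Lemma \ref{lAdjoin}(ii) then gives
\[
\dim\Sel_T(D')=\dim\Sel_T(D)-1.
\]
But $D'$ is again reduced, with the same line $T$, so this step can be repeated indefinitely. This is absurd, and the theorem follows.
\end{proof}

\end{document}
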